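\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\MK}{\mathcal{K}}
\newcommand{\bg}{\bar g}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}

\begin{document}

\title[Ricci Flows Joining Negative Einstein Metrics]{Ricci Flows Joining Einstein Metrics of Negative Scalar Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

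\begin{abstract}
In every dimension $n\geq 4$, we construct a closed manifold with an eternal normalized Ricci flow that converges to one Einstein metric of negative scalar curvature in the past and to a different one in the future. There is no such flow in lower dimensions or among K\"ahler metrics. The manifold is obtained by gluing an AdS--Schwarzschild metric into a closed hyperbolic manifold, along a geodesic whose length is close to a critical value. At that value the obstruction space has dimension at most one, and the Ricci flow reduces to a flow on a line. As an application, we obtain compact Ricci flows that come out of a point, satisfy scale invariant bounds for all time, and are not self-similar.
\end{abstract}

\maketitle

\section{Introduction}
In \cite{Ham}, Hamilton introduced the Ricci flow as a way of deforming a metric towards an Einstein metric. Over a closed $n$-manifold $M$, the normalization suited to negative scalar curvature is
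\begin{equation}\label{NRF}
\partial_t g=-2E(g),\qquad E(g):=\Ric(g)+(n-1)g.
\end{equation}
From now on, an Einstein metric is a solution of $E(g)=0$ unless we say otherwise. The volume does not increase along an eternal solution of \eqref{NRF} with bounded curvature. One can therefore think of the Einstein metrics as critical points, and of the eternal solutions as the flow lines of a Morse theory.

In positive scalar curvature, flow lines between different Einstein metrics are known to exist. For example, Bakas, Kong and Ni \cite{BKN} found them on generalized Hopf fibrations, where the equation becomes a system of ordinary differential equations. This leads to the question of whether the Ricci flow can ever join two different Einstein metrics of \emph{negative} scalar curvature on a closed manifold. We know of no earlier example.

The classical evidence points towards rigidity. For $n\leq 3$, and for K\"ahler metrics, the volume of an Einstein metric is fixed by topological data, so there are no flow lines. Negatively curved Einstein metrics are linearly stable by a theorem of Koiso \cite{Koi}, and so are negative K\"ahler--Einstein metrics \cite{DWW}. On the other side, Headrick and Wiseman \cite{HW} numerically found a Ricci flow from a small Schwarzschild black hole to a large one, over a four-manifold with boundary.

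There are two difficulties in the closed case. A negative Einstein metric has no Killing fields, so continuous symmetry cannot be used. Moreover, it is not enough to find an unstable Einstein metric. An ancient solution does come out of such a metric \cite{Kro}, but nothing prevents it from becoming singular. We deal with both points by gluing at a degenerate parameter, where two Einstein metrics are about to merge.

Let $X$ be a closed hyperbolic $n$-manifold containing a closed geodesic of length $\ell$, with trivial holonomy and a wide tubular neighborhood. Let $M$ be obtained by replacing the tube $S^1\times D^{n-1}$ with $D^2\times S^{n-2}$. As observed by Hawking and Page \cite{HP} for $n=4$, there are two AdS--Schwarzschild metrics on $\R^2\times S^{n-2}$ asymptotic to the tube whenever
$$\ell<\ell_c:=\frac{2\pi}{\sqrt{(n-1)(n-3)}},$$
and they come together as $\ell\to\ell_c$. Taking $\ell$ close to $\ell_c$, we obtain our main result:

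\begin{theorem}\label{main}
Let $n\geq 4$, $d\geq 2$ and $\epsilon>0$. There exist a closed connected oriented $n$-manifold $M$ and a smooth solution $g(t)$, $t\in\R$, of \eqref{NRF} over $M$ such that:

(1) as $t\to\pm\infty$, $g(t)$ converges smoothly to metrics $g_\pm$ with $\Ric(g_\pm)=-(n-1)g_\pm$,

(2) $\Vol(g_+)<\Vol(g_-)$, so that $g_+$ and $g_-$ are not homothetic,

(3) for all $t$ we have $|E(g(t))|<\epsilon$, $|\Rm(g(t))|\leq C$ and $\mathrm{inj}(g(t))\geq C^{-1}$, where $C$ depends only on $n$,

(4) there is a diffeomorphism $\psi$ of $M$ with $\|\psi^*g_+-g_-\|_{C^d(g_-)}<\epsilon$.
\end{theorem}

The condition $n\geq 4$ is sharp, see Proposition \ref{sharp}. Removing the normalization gives the following:

\begin{corollary}\label{point}
For every $n\geq 4$ there is a solution $\tilde g(\tau)$, $\tau\in(0,\infty)$, of $\partial_\tau\tilde g=-2\Ric(\tilde g)$ over a closed $n$-manifold such that:

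(1) $|\Rm|\leq C/\tau$ and $\mathrm{diam}\leq C\sqrt\tau$ for some constant $C$ and all $\tau$,

(2) $\tau^{-1}\tilde g(\tau)$ converges smoothly as $\tau\to0$ and as $\tau\to\infty$, and the two limits are not homothetic.
\end{corollary}

The elliptic part of the proof follows the pattern of the Dehn filling theorem of Anderson \cite{And} and Bamler \cite{Bam}; cf.\ also Fine and Premoselli \cite{FP}. In those constructions the linearized operator is uniformly invertible. Here it is essential that it is not. The hyperbolic manifolds come from the construction of Agol \cite{Ago} and Belolipetsky and Thomson \cite{BT}. The zero mode of the AdS--Schwarzschild metric at the critical length was studied by Prestidge \cite{Pre}. Chru\'sciel, Delay and Klinger \cite{CDK} proved non-degeneracy of these metrics in various ranges of mass and dimension. We need to control the kernel at the critical mass in all dimensions, and we give a direct proof. The reduction of the flow is a version of the center manifold construction, as in Mielke \cite{Mie}, with constants that do not depend on $M$.

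The paper is arranged as follows. In Section 2, we recall the monotonicity of the volume and describe the pieces to be glued. In Section 3, we fix the gauge. In Section 4, we bound the kernel of the linearized operator over the AdS--Schwarzschild metrics. In Section 5, we construct two nearby Einstein metrics on $M$. In Section 6, we build a one-dimensional model for the flow near them and prove Theorem \ref{main}. In Section 7, we prove Corollary \ref{point} and the sharpness of the dimension. The hyperbolic manifolds are constructed in the Appendix.

\section{Preliminaries on the Normalized Flow and the Model Metrics}
Throughout the paper, we write $m:=n-2$.

\subsection{The Volume}
\begin{lemma}\label{volume}
Let $g(t)$, $t\in\R$, solve \eqref{NRF} over a closed connected manifold, with uniformly bounded scalar curvature. Then either $g(t)$ is independent of $t$, or $\Vol(g(t))$ is strictly decreasing.
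\end{lemma}
\begin{proof}
The function $P:=\Scal+n(n-1)$ satisfies
$$\partial_tP=\Delta P+2|E|^2-2(n-1)P,\qquad \frac{d}{dt}\Vol=-\int P.$$
Hence $\min P(t)\geq e^{-2(n-1)(t-t_0)}\min P(t_0)$ for $t\geq t_0$. Letting $t_0\to-\infty$ gives $P\geq0$. If $P$ has a zero at time $t_1$, the strong maximum principle gives $P=0$, and hence $E=0$, for $t\leq t_1$. In this case the solution is constant by forward uniqueness.
\end{proof}

\subsection{The AdS--Schwarzschild Metrics}\label{model}
Let $g_S$ be the round metric of $S^m$. For $s>0$, set
$$\omega=s^{m-1}(s^2+1),\qquad V(r)=r^2+1-\omega r^{1-m},\qquad \mu(r)=\omega r^{-m-1},$$
so that $V(s)=0$ and
\begin{equation}\label{Vder}
V'=r\big(2+(m-1)\mu\big),\qquad V''=2-m(m-1)\mu .
\end{equation}
We also set
$$\kappa(s)=\frac{V'(s)}2=\frac{(m+1)s^2+m-1}{2s},\qquad \ell(s)=\frac{2\pi}{\kappa(s)}.$$
The AdS--Schwarzschild metric is
\begin{equation}\label{AdS}
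g_s=V\,d\theta^2+V^{-1}dr^2+r^2g_S,\qquad r\geq s,\quad\theta\in\R/\ell(s)\mathbb Z .
\end{equation}
It is a smooth complete Einstein metric on $Z:=\R^2\times S^m$, with polar coordinates $(\sqrt{r-s},\kappa\theta)$ on $\R^2$. Its curvature operator is diagonal, with sectional curvatures
\begin{equation}\label{sec}
-1+\tfrac12m(m-1)\mu,\qquad -1-\tfr{}{}\tfrac12(m-1)\mu,\qquad -1+\mu
\end{equation}
on the plane tangent to $\R^2$, on the mixed planes, and on the planes tangent to $S^m$ respectively. In particular, $|\Rm|^2=2n(n-1)+c_n\mu^2$ with $c_n>0$, and $\max\mu=1+s^{-2}$.

The function $\kappa$ has a single critical point, namely its minimum at
$$s_c=\sqrt{(m-1)/(m+1)},$$
and $\ell(s_c)=\ell_c$. Thus every $\ell<\ell_c$ equals $\ell(s)$ for two values $s_1<s_c<s_2$, both of which tend to $s_c$ as $\ell\to\ell_c$.

For $s$ near $s_c$, we identify the manifolds $Z$ with each other using the angle $\kappa\theta$ and diffeomorphisms $[s_c,\infty)\to[s,\infty)$. We choose these to depend smoothly on $s$, to be translations near the endpoint, and to be the identity for $r\geq2$. Then $g_s$ is a smooth family of metrics on one manifold.

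\subsection{Hyperbolic Manifolds with Wide Tubes}
Let $T(\ell,R)$ be the hyperbolic tube
$$(1+r^2)\,d\theta^2+(1+r^2)^{-1}dr^2+r^2g_S,\qquad 0\leq r\leq R,\quad\theta\in\R/\ell\mathbb Z.$$
The following is proved in the Appendix.

\begin{proposition}\label{tubes}
There is a dense set $\Lambda\subset(0,\infty)$ with the following property. For every $\ell\in\Lambda$ and $R>0$, there is a closed connected oriented hyperbolic $n$-manifold $X$, with injectivity radius at least $\ell/12$, that contains an isometric copy of $T(\ell,R)$.
\end{proposition}

\section{Gauge Fixing and the Parabolic System}
We fix an integer $k\geq n+d$ and write $\|\cdot\|_j$ for the norm of the Sobolev space $H^j$, $j\geq 0$. A family of metrics has \emph{bounded geometry} if the injectivity radii have a common positive lower bound and each derivative of the curvature has a common upper bound. A constant is \emph{uniform} if it depends only on $n$, $k$ and these bounds. The constants in the Sobolev embeddings, the multiplication theorems and the elliptic estimates are uniform. In particular, they do not depend on the volume.

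Let $\bg$ be a reference metric on a closed manifold $M$. Following DeTurck \cite{DeT}, set
$$W^a=g^{bc}\big(\Gamma^a_{bc}(g)-\Gamma^a_{bc}(\bg)\big),\qquad F_{\bg}(g)=2E(g)-\Lie_Wg .$$
Here $-W$ is the tension field of $\mathrm{id}:(M,g)\to(M,\bg)$. We have the expansion
\begin{equation}\label{expand}
F_{\bg}(\bg+h)=2E(\bg)+L_{\bg}h+E(\bg)\circ h+h\circ E(\bg)-Q(h),\qquad L_{\bg}:=\nabla^*\nabla-2\mathring R,
\end{equation}
where $\mathring R$ is the action of the curvature on symmetric tensors, normalized by $\mathring R\bg=\Ric(\bg)$. The term $Q(h)$ is a sum of contractions of $h\otimes\nabla^2h$, $\nabla h\otimes\nabla h$ and $\Rm\otimes h\otimes h$, with coefficients depending smoothly on $h$. Since $H^k$ is an algebra, for $h,h'$ small in $H^{k+1}$ we have, with a uniform constant,
\begin{equation}\label{quad}
\begin{split}
\|Q(h)-Q(h')\|_k\leq{}& C\big(\|h\|_{k+1}+\|h'\|_{k+1}\big)\|h-h'\|_{k+2}\\
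&+C\big(\|h\|_{k+2}+\|h'\|_{k+2}\big)\|h-h'\|_{k+1}.
\end{split}
\end{equation}

The Bianchi operator $B_g=\delta_g+\frac12d\tr_g$ annihilates $E(g)$, so
\begin{equation}\label{bianchi}
\nabla^*\nabla W-\Ric(W)=-B_g\big(F_{\bg}(g)\big),
\end{equation}
where the left side is computed with $g$. Integration by parts gives the following standard fact.

\begin{lemma}\label{gaugeEinstein}
If $F_{\bg}(g)=0$ and $\Ric(g)<0$, then $W=0$ and $g$ is Einstein.
\end{lemma}

We will also have to move a given Einstein metric into this gauge.

\begin{lemma}\label{slice}
Let $\bg$ and $g$ be Einstein metrics on $M$. If $\|g-\bg\|_{k+2}$ is smaller than a uniform constant, then there is a diffeomorphism $\phi$ with
$$F_{\bg}(\phi_*g)=0,\qquad\|\phi_*g-\bg\|_{k+2}\leq C\|g-\bg\|_{k+2},$$
where $C$ is uniform.
\end{lemma}
\begin{proof}
We look for a harmonic map $\phi:(M,g)\to(M,\bg)$ of the form $\phi(x)=\exp_xU(x)$. Parallel transporting the tension field back to $x$ gives a smooth map $(U,g)\mapsto\tau(U,g)$ from a neighborhood of $(0,\bg)$ in $H^{k+3}\times H^{k+2}$ to $H^{k+1}$, with uniformly bounded derivatives. It vanishes at $(0,\bg)$. Its derivative in $U$ at that point is $-(\nabla^*\nabla+n-1)$, which has a uniformly bounded inverse. The implicit function theorem gives a solution with $\|U\|_{k+3}\leq C\|g-\bg\|_{k+2}$.

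The map $\phi$ is smooth by elliptic regularity. It is $C^1$ close to the identity, so it is a diffeomorphism. The metric $\phi_*g$ is Einstein and has $W=0$. The estimate follows from $\phi_*g-\bg=\phi_*(g-\phi^*\bg)$.
\end{proof}

\section{The Kernel over the Model Metrics}
Let $\MK_s$ be the $L^2$ kernel of $L_{g_s}$ over $Z$. The purpose of this section is to prove:

\begin{proposition}\label{kernel}
There is a compact interval $I\subset(0,1)$ with $s_c$ in its interior such that $\dim\MK_{s_c}\leq1$, and $\MK_s=0$ for $s\in I\setminus\{s_c\}$.
\end{proposition}

Let $h\in\MK_s$. By elliptic estimates, all derivatives of $h$ lie in $L^2$ and tend to zero at infinity. Since $g_s$ is Einstein, we have
$$(\nabla^*\nabla+2(n-1))\tr h=0,\qquad(\nabla^*\nabla+n-1)\delta h=0 .$$
Therefore $\tr h=0$ and $\delta h=0$, and $h$ solves the linearized Einstein equation. Integrating by parts with cut-off functions, we also get:
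\begin{equation}\label{puregauge}
\text{if }h\in\MK_s\text{ and }h=\Lie_Ug_s\text{ for a smooth vector field }U\in L^2,\text{ then }h=0.
\end{equation}

\subsection{Reduction to Static Scalar Modes}
Write $g_s=g_2+r^2g_S$, and let $\hat e$ be the unit multiple of the trace-free tensor $mg_2-2r^2g_S$. We decompose a trace-free tensor as $h=u\hat e+h^\perp$ with $h^\perp$ orthogonal to $\hat e$. By \eqref{sec}, $\hat e$ is an eigenvector of $\mathring R$ with eigenvalue $1+\frac12(m-1)(m+2)\mu$. The other trace-free eigenvalues are the negatives of the three numbers in \eqref{sec}. Hence
\begin{equation}\label{curvbound}
2\lan\mathring Rh,h\ran\leq\big(2+(m-1)(m+2)\mu\big)u^2+\big(2+(m-1)\mu\big)|h^\perp|^2 .
\end{equation}
Denote by $\bar u$ the average of $u$ over $\theta$.

\begin{lemma}\label{inject}
For $s$ near $s_c$, the map $h\mapsto\bar u$ is injective on $\MK_s$.
\end{lemma}
\begin{proof}
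Suppose $\bar u=0$. The tensor $\hat e$ is parallel in the directions of $\R^2$. We drop the derivatives along $S^m$, apply Kato's inequality to $w:=|h^\perp|$, and apply Wirtinger's inequality in $\theta$ to $u$. By \eqref{curvbound},
$$0=\lan L_{g_s}h,h\ran\geq J_1+J_2,$$
where
$$J_1=\int_Z Vw_r^2-\big(2+(m-1)\mu\big)w^2,\qquad J_2=\int_Z Vu_r^2+\Big(\frac{\kappa^2}V-2-(m-1)(m+2)\mu\Big)u^2 .$$
For a function $\psi(r)>0$ we have $\Delta\psi=r^{-m}(r^mV\psi')'$, and
\begin{equation}\label{hardy}
\int_ZVv_r^2\geq\int_ZV\psi^2\big((v/\psi)_r\big)^2-\frac{\Delta\psi}{\psi}v^2 .
\end{equation}
This is an identity if $v$ is supported in a compact subset of $\{r>s\}$. It extends to the two cases below by cutting off at infinity and using Fatou's lemma. There is no boundary term at $r=s$, because $V(s)=0$ in the first case and $u=O(\sqrt V)$ in the second. We will use the formula
$$-r^b\Delta r^{-b}=b(m+1-b)+b(m-1-b)r^{-2}+b^2\mu .$$

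First take $v=w$ and $\psi=r^{1-m}$. We obtain
$$J_1\geq\int_ZV\psi^2\big((w/\psi)_r\big)^2+(m-2)\big(2+(m-1)\mu\big)w^2\geq0 .$$
If $m\geq3$, then $J_1=0$ forces $w=0$. If $m=2$, it forces $w$ to be a multiple of $1/r$ on each ray, and again $w=0$ because $w\in L^2$.

Next take $v=u$ and $\psi=\sqrt V\,r^{-m}$. Set $q=(V'^2/4-\kappa^2)/V$ and $\sigma=1-r^2\mu$, so that $V=r^2+\sigma$. Using \eqref{Vder} and $\Delta\sqrt V=(m+1+V'^2/4V)\sqrt V$, we compute
\begin{equation}\label{potential}
\begin{split}
&-\frac{\Delta\psi}\psi+\frac{\kappa^2}V-2-(m-1)(m+2)\mu\\
&\qquad=2(m-2)+(m-1)(m-2)\mu+(1-q)-\frac{m\sigma}{r^2}.
\end{split}
\end{equation}
The function $(1-q)V$ vanishes at $r=s$. Its derivative is $\frac12m(m-1)\mu V'\geq m(m-1)r\mu$. Integrating, we get
$$1-q\geq\frac{m(s^2+\sigma)}{r^2+\sigma}>0\qquad\text{for }r>s .$$
So \eqref{potential} is positive where $\sigma\leq0$. Where $\sigma>0$, it is positive as soon as $rs>\sigma$. With $x=r/s$, this condition reads $s^2x+(1+s^2)x^{1-m}>1$. By the arithmetic-geometric mean inequality, the left side is at least
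$$m\Big(\frac{s^2}{m-1}\Big)^{\frac{m-1}m}(1+s^2)^{\frac1m}.$$
At $s=s_c$ this equals $\frac m{m+1}(2m)^{1/m}$, which exceeds $1$ because $2m>(1+\frac1m)^m$. Thus \eqref{potential} is positive for all $r>s$ when $s$ is near $s_c$. It follows that $J_2\geq0$, with equality only if $u=0$. We conclude that $h=0$.
\end{proof}

The map of Lemma \ref{inject} commutes with the action of $O(2)\times O(m+1)$. Hence every element of $\MK_s$ is $O(2)$-invariant. Moreover, every irreducible summand of $\MK_s$ is isomorphic to the space of spherical harmonics $Y$ of some degree $j$, with $\Delta_SY=-\nu Y$ and $\nu=j(j+m-1)$. Since the restriction of this representation to $O(m)$ is multiplicity free, Frobenius reciprocity shows that the element corresponding to $Y$ has the form
\begin{equation}\label{mode}
h=2Y\big(\alpha V d\theta^2+\beta V^{-1}dr^2+\gamma r^2g_S\big)+f\,(dr\otimes dY+dY\otimes dr)+2\zeta r^2(\nabla_S^2Y)^\circ .
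\end{equation}
Here $\circ$ denotes the trace-free part. The coefficients are functions of $r$, smooth up to $r=s$. The last term is absent if $j\leq1$, and the term with $f$ is absent if $j=0$.

\subsection{Modes of Positive Degree}
For $U=\xi(r)YV\partial_r+\eta(r)\nabla_SY$, the tensor $\Lie_Ug_s$ has the form \eqref{mode}, with
\begin{equation}\label{gauge}
\alpha=\tfrac12V'\xi,\quad\beta=V\xi'+\tfrac12V'\xi,\quad\gamma=\frac Vr\xi-\frac\nu m\eta,\quad f=\xi+r^2\eta',\quad\zeta=\eta .
\end{equation}
We use this freedom to remove $f$ and $\zeta$, as in Regge and Wheeler \cite{RW}. Write a dot for $r\frac d{dr}$, and set $p=rV'/2V>0$. Note that $pV$ is smooth and positive up to $r=s$.

\begin{lemma}\label{ode}
Suppose $j\geq1$, and let \eqref{mode} be a solution of the linearized Einstein equation with $f=\zeta=0$. Then
\begin{align}
\dot\alpha+(m-1)\dot\gamma&=(1-p)\alpha+(p+m-1)\beta,\label{codazzi}\\
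p\dot\gamma&=p(\alpha+\beta)-\alpha+\frac{\nu\alpha+(m-1)(\nu-m)\gamma}{mV}.\label{gauss}
\end{align}
If $j\geq2$, we also have $\alpha+\beta+(m-2)\gamma=0$.
\end{lemma}
\begin{proof}
Consider a metric $e^{2A}d\theta^2+e^{2B}dr^2+e^{2G}g_S$, where $A,B,G$ are functions of $r$ and of the point of $S^m$. We vary $A,B,G$ by $\alpha Y,\beta Y,\gamma Y$. The level sets $\Sigma$ of $r$ have principal curvatures $k_1=e^{-B}A'$ and, with multiplicity $m$, $k_2=e^{-B}G'$. For an Einstein metric, the Codazzi and Gauss equations are
$$(k_2-k_1)\,d_SA=d_Sk_1+(m-1)\,d_Sk_2,\qquad\Scal_\Sigma-2mk_1k_2-m(m-1)k_2^2=\text{const}.$$
The variations of $k_1$, $k_2$ and $\Scal_\Sigma$ are
$$\frac{\sqrt V}r(\dot\alpha-p\beta)Y,\qquad\frac{\sqrt V}r(\dot\gamma-\beta)Y,\qquad\frac2{r^2}\big(\nu\alpha+(m-1)(\nu-m)\gamma\big)Y .$$
The Codazzi equation gives \eqref{codazzi}. The Gauss equation, after we subtract \eqref{codazzi}, gives \eqref{gauss}. Finally, the variation of the trace-free part of the Ricci tensor along $S^m$ is $-(\alpha+\beta+(m-2)\gamma)(\nabla^2_SY)^\circ$.
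\end{proof}

\begin{lemma}\label{positive}
If $h\in\MK_s$ has the form \eqref{mode} with $j\geq1$, then $h=0$.
\end{lemma}
\begin{proof}
We first show that $h=\Lie_Ug_s$ for a smooth $U$ as above.

Suppose $j\geq2$. Take $\eta=\zeta$ and $\xi=f-r^2\zeta'$, and let $\tilde\alpha,\tilde\beta,\tilde\gamma$ be the coefficients of $h-\Lie_Ug_s$. They are bounded near $r=s$, and Lemma \ref{ode} applies to them. Since $h$ and $\nabla h$ tend to zero at infinity, so do $\alpha,\gamma,f,\zeta$ and $\dot\zeta$. Thus $\xi=o(r)$. As $\frac12V'-V/r=O(r^{-1})$, \eqref{gauge} gives
\begin{equation}\label{decay}
\tilde\alpha-\tilde\gamma\to0\qquad\text{as }r\to\infty .
\end{equation}
Set $y=\tilde\alpha-\tilde\beta$ and $z=\tilde\beta-\tilde\gamma$. The last relation of Lemma \ref{ode} says that $m\tilde\gamma=-y-2z$. Equations \eqref{codazzi} and \eqref{gauss} become
\begin{align*}
\dot z&=py-(m-2)z,\\
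\dot y&=-(2p+m-2)y+\frac{(m-1)(V-1)}{pV}\,y+\frac{\nu-2m+2+(m-2)V}{pV}\,z .
\end{align*}
The coefficient of $z$ in the second equation is positive, because $\nu\geq2m+2$. Using $\dot V=2pV$, we find that
$$(Vyz)^{\displaystyle\cdot}\geq c(r)\,Vyz,$$
where $c$ is continuous on $[s,\infty)$. Since $Vyz$ vanishes at $r=s$, we get $yz\geq0$. Hence $|y+z|=|y|+|z|$. At infinity we have $p=1+O(r^{-2})$, so adding the two equations gives
$$|\dot y+\dot z|\leq Cr^{-2}|y+z|.$$
If $(y,z)$ is not identically zero, then it has no zero in $(s,\infty)$, and therefore $y+z$ has a non-zero limit. This contradicts \eqref{decay}. So $y=z=0$ and $h=\Lie_Ug_s$.

Suppose $j=1$, so that $\nu=m$. We solve $\xi+r^2\eta'=f$ and $V\xi/r-\eta=\gamma$. Eliminating $\eta$ gives
$$rV\xi'+(1+rV'-V)\xi=f+r^2\gamma'.$$
At $r=s$, the function $rV$ has a simple zero with positive slope, and the coefficient of $\xi$ is positive. So integration from $s$ gives a solution that is smooth up to $r=s$. The tensor $h-\Lie_Ug_s$ has only two coefficients $\tilde\alpha,\tilde\beta$. By \eqref{gauss},
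$$\tilde\beta=-\Big(1+\frac{1-V}{pV}\Big)\tilde\alpha .$$
Then \eqref{codazzi} has the form $\dot{\tilde\alpha}=-c(r)\tilde\alpha$ with $c\geq p$ near $r=s$. A non-zero solution grows at least like $V^{-1/2}$ as $r\to s$. Hence $\tilde\alpha=\tilde\beta=0$, and again $h=\Lie_Ug_s$.

In both cases the coefficients of $h$ are now given by \eqref{gauge}. At infinity, $\alpha$, $\gamma$ and $f$ tend to zero and lie in $L^2(r^mdr)$. The formula for $\alpha$ shows that the same holds for $r\xi$, and the formula for $\gamma$ shows that $\eta\to0$. The formula for $f$ then gives
$$r\eta(r)=-\int_1^\infty(f-\xi)(rx)\,x^{-2}\,dx,$$
which lies in $L^2(r^mdr)$ by Minkowski's inequality. Therefore $U\in L^2$, and $h=0$ by \eqref{puregauge}.
\end{proof}

\subsection{Invariant Modes}
\begin{proof}[Proof of Proposition \ref{kernel}]
By Lemmas \ref{inject} and \ref{positive}, for $s$ near $s_c$ every $h\in\MK_s$ has the form \eqref{mode} with $Y=1$. Consider a smooth metric $dt^2+a(t)^2d\theta^2+b(t)^2g_S$ on $Z$, with $\theta$ of period $\ell(s)$. Smoothness requires $a(0)=0$, $a_t(0)=\kappa(s)$ and $b_t(0)=0$. The Einstein equation implies
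$$(b_t/a)_t=0,\qquad bb_{tt}+bb_ta_t/a+(m-1)(b_t^2-1)=(m+1)b^2 .$$
At $t=0$, the second equation gives $b_{tt}(0)=\kappa(b(0))$. We obtain two first integrals:
\begin{equation}\label{birkhoff}
\frac{b_t}a=\frac{\kappa(b(0))}{\kappa(s)},\qquad b^{m-1}(b^2+1-b_t^2)=b(0)^{m-1}(b(0)^2+1).
\end{equation}
They hold to first order along any invariant solution of the linearized equation. For $h$, the first of them reads
$$(r\gamma)'-\alpha-\beta=\frac{s\kappa'(s)}{\kappa(s)}\,\gamma(s).$$
The left side tends to zero at infinity, so $\kappa'(s)\gamma(s)=0$.

Suppose $\gamma(s)=0$. Then $U=r\gamma\,\partial_r$ is smooth and lies in $L^2$, and $h-\Lie_Ug_s$ has coefficient $\tilde\gamma=0$. The second integral in \eqref{birkhoff} gives $\tilde\beta=0$, and then the first gives $\tilde\alpha=0$. So $h=0$ by \eqref{puregauge}. Thus $h\mapsto\gamma(s)$ is injective on $\MK_s$, and it vanishes unless $s=s_c$.
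\end{proof}

\section{Constructing Einstein Metrics}
\subsection{Approximate Solutions}
Let $s\in I$ with $\ell:=\ell(s)\in\Lambda$, and let $R\geq10$. Take $X\supset T(\ell,R)$ from Proposition \ref{tubes}. We remove the part $\{r<2\}$ of the tube, glue in the part $\{r\leq2\}$ of $Z$, and call the result $M_{\ell,R}$. It is a closed connected oriented manifold.

Fix a cut-off function $\chi$ equal to $1$ on $(-\infty,\frac13]$ and to $0$ on $[\frac23,\infty)$. Define a metric $g_{s,R}$ on $M_{\ell,R}$ as follows. On $\{r\leq R\}$ it is given by \eqref{AdS}, with $V$ replaced by
$$r^2+1-\chi(r/R)\,\omega r^{1-m}.$$
Elsewhere it is the hyperbolic metric. The metrics $g_{s,R}$ have bounded geometry, with bounds depending only on $n$.

\begin{proposition}\label{approx}
With a constant $C$ independent of $s$ and $R$, we have:

(1) $\|E(g_{s,R})\|_k\leq CR^{-(n-1)/2}$,

(2) $\|g_{s_1,R}-g_{s_2,R}\|_{k+2}\leq C|s_1-s_2|$, if $s_1,s_2\in I$ and $\ell(s_1)=\ell(s_2)=\ell$.
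\end{proposition}
\begin{proof}
On $\{2\leq r\leq R\}$, the metric $g_{s,R}$ differs from the hyperbolic metric by $O(r^{1-n})$, with all derivatives, and the volume form is $r^{n-2}dr\,d\theta\,d\mathrm{vol}_S$. The tensor $E(g_{s,R})$ is supported in $\{R/3\leq r\leq R\}$, which gives (1). The difference in (2) is $O(|s_1-s_2|r^{1-n})$ with all derivatives, and $r^{1-n}$ is square integrable.
\end{proof}

\subsection{Small Eigenvalues}
\begin{proposition}\label{spectrum}
Let $\bg$ be a smooth metric on $M_{\ell,R}$ with $\|\bg-g_{s,R}\|_{C^2}\leq\delta$, where $R\geq1/\delta$.

(1) For each $s\in I\setminus\{s_c\}$ there is $\lambda(s)>0$ such that, if $\delta\leq\lambda(s)$, then $L_{\bg}$ has no eigenvalue in $[-\lambda(s),\lambda(s)]$.

(2) There is $\lambda_0>0$, depending only on $n$, such that if $\delta\leq\lambda_0$ and $|s-s_c|\leq\lambda_0$, then $L_{\bg}$ has at most one eigenvalue in $[-\lambda_0,\lambda_0]$, counted with multiplicity.
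\end{proposition}
\begin{proof}
On a closed hyperbolic manifold, Koiso's Weitzenb\"ock formula \cite{Koi} gives $\int|\nabla h|^2\geq n\int|h|^2$ for trace-free $h$. On multiples of the metric, $L=\nabla^*\nabla+2(n-1)$. Therefore
$$\lan Lh,h\ran\geq(n-2)\|h\|_0^2\geq2\|h\|_0^2,\qquad\lan Lh,h\ran\geq\|\nabla h\|_0^2-2\|h\|_0^2 .$$
If $r_0$ is large and $\delta$ is small, $\bg$ is $C^2$ close to the metric of $X$ outside $\{r\leq r_0\}$. Hence $\lan L_{\bg}h,h\ran\geq\|h\|_0^2$ for every $h$ supported there.

Choose $\chi_1,\chi_2$ with $\chi_1^2+\chi_2^2=1$ and $|\nabla\chi_1|^2+|\nabla\chi_2|^2\leq\frac12$, such that $\chi_1=1$ on $\{r\leq r_0\}$ and $\chi_1$ is supported in a fixed compact set $\Omega=\{r\leq r_1\}$. For all $h$ we get
\begin{equation}\label{core}
\lan L_{\bg}h,h\ran\geq\sum_{i=1}^2\lan L_{\bg}\chi_ih,\chi_ih\ran-\tfrac12\|h\|_0^2\geq\tfrac12\|h\|_0^2-C\|h\|^2_{L^2(\Omega)} .
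\end{equation}

Now take a sequence with $\delta\to0$ and $s\to s_\infty$, and suppose that $L_{\bg}$ has $N$ orthonormal eigentensors whose eigenvalues tend to zero. They are bounded in $H^1$. After passing to a subsequence, they converge in $L^2$ on compact subsets of $Z$ to elements of $\MK_{s_\infty}$. By \eqref{core}, no non-trivial linear combination of the limits vanishes on $\Omega$. Thus $\dim\MK_{s_\infty}\geq N$. If (1) or (2) failed, we would get such a sequence with $s_\infty=s$ and $N=1$, or with $s_\infty=s_c$ and $N=2$. Both contradict Proposition \ref{kernel}.
\end{proof}

\subsection{Gluing at Non-critical Mass}
\begin{proposition}\label{glue}
Fix $s\in I\setminus\{s_c\}$ with $\ell(s)\in\Lambda$. For all large $R$ there is a smooth Einstein metric $\bg_{s,R}$ on $M_{\ell,R}$ with
$$\|\bg_{s,R}-g_{s,R}\|_{k+2}\leq C(s)R^{-(n-1)/2}.$$
These metrics have bounded geometry, with bounds depending only on $n$.
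\end{proposition}
\begin{proof}
Take $g_{s,R}$ as the reference metric. By Proposition \ref{spectrum}(1) and the elliptic estimates, $L:H^{k+2}\to H^k$ has an inverse whose norm is bounded independently of $R$. By Proposition \ref{approx}(1), the same holds for the full linear part of \eqref{expand} when $R$ is large. Using \eqref{quad}, the contraction principle gives a solution of $F(g_{s,R}+h)=0$ with $\|h\|_{k+2}\leq C(s)R^{-(n-1)/2}$.

For large $R$, $h$ is as small as we like in $C^3$. The equation is elliptic, so all derivatives of $h$ are bounded in terms of $n$. The Ricci curvature of $g_{s,R}+h$ is negative, and Lemma \ref{gaugeEinstein} applies.
\end{proof}

\section{Local Model for the Flow}
Let $\bg$ be an Einstein metric on a closed manifold $M$, and write $L=L_{\bg}$. By \eqref{expand}, the Ricci--DeTurck flow $\partial_t\hat g=-F_{\bg}(\hat g)$ for $\hat g=\bg+h$ is
\begin{equation}\label{DT}
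\partial_th+Lh=Q(h).
\end{equation}
We will show that a second stationary solution close to $0$ forces a flow line to exist.

\subsection{A Flow on a Line}
\begin{proposition}\label{line}
Suppose that

(a) $L$ has at most one eigenvalue in $[-\lambda_0,\lambda_0]$, counted with multiplicity,

(b) $0$ is not an eigenvalue of $L$.

\noindent There are constants $\rho_0$ and $C_0$, depending only on $\lambda_0$ and on uniform constants, with the following property. If $\rho\leq\rho_0$, and \eqref{DT} has a stationary solution $h_*\neq0$ with $\|h_*\|_{k+2}\leq\rho/C_0$, then \eqref{DT} has a non-constant solution $h(t)$, $t\in\R$, such that

(1) $\|h(t)\|_{k+1}\leq C_0\rho$ for all $t$,

(2) the curve $h(t)$ has finite length in $H^{k+1}$, and its two limits are stationary solutions.
\end{proposition}

The constants do not depend on the distance from $0$ to the spectrum. This is what allows us to apply the proposition near the critical length.

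\begin{proof}
If $L$ had no eigenvalue in $[-\lambda_0/4,\lambda_0/4]$, then \eqref{quad} would give
$$\|h_*\|_{k+2}\leq C\|Q(h_*)\|_k\leq C\|h_*\|_{k+2}^2,$$
which is impossible for small $\rho$. So there is a unit eigentensor $e$ with eigenvalue $\lambda$, $|\lambda|\leq\lambda_0/4$. Its Sobolev norms are uniformly bounded. Let $\Pi$ be the orthogonal projection to $e^\perp$.

\emph{The linear equation.} For paths of tensors, define
$$[w]_t=\|w\|_{L^2([t,t+1];H^{k+2})}+\sup_{[t,t+1]}\|w\|_{k+1},\qquad |f|_t=\|f\|_{L^2([t,t+1];H^k)} .$$
The eigenvalues $\lambda_i$ of $L$ on $e^\perp$ satisfy $|\lambda_i|>\lambda_0$. By the elliptic estimates, for $j\leq k+2$ the norm $\|w\|_j^2$ is uniformly equivalent on $e^\perp$ to $\sum|\lambda_i|^jw_i^2$, where the $w_i$ are the Fourier coefficients.

We solve $\partial_tw+Lw=f$ on $e^\perp$ by integrating from $-\infty$ when $\lambda_i>0$ and from $+\infty$ when $\lambda_i<0$. Call the solution $\mathcal Gf$. Then $|w_i|$ is bounded by the convolution of $|f_i|$ with $e^{-|\lambda_i||t|}$. The restriction of this kernel to $\{|t|\geq D\}$ has $L^1$ norm $2|\lambda_i|^{-1}e^{-|\lambda_i|D}$ and $L^2$ norm $|\lambda_i|^{-1/2}e^{-|\lambda_i|D}$. Splitting $f$ into pieces supported in unit intervals and using Young's inequality, we get
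\begin{equation}\label{green}
[\mathcal Gf]_t\leq C\sum_{j\in\mathbb Z}e^{-\lambda_0|j|}|f|_{t+j}.
\end{equation}
In addition, for small paths \eqref{quad} gives
\begin{equation}\label{quad2}
|Q(h)-Q(h')|_t\leq C\big([h]_t+[h']_t\big)[h-h']_t .
\end{equation}

\emph{The fixed point.} Let $\mathcal B$ be the set of pairs $(x,w)$ such that $x:\R\to\R$ is continuous, $w:\R\to e^\perp$ is continuous in $H^{k+1}$, and
$$\sup_te^{-\lambda_0|t|/2}|x(t)|<\infty,\qquad\sup_t\,[w]_t\leq\rho .$$
It is complete for the distance
$$\sup_te^{-\lambda_0|t|/2}\big(|x(t)-x'(t)|+[w-w']_t\big).$$
Let $\hat x$ be the point of $[-\rho,\rho]$ nearest to $x$, and put $h=\hat xe+w$. Then $[h]_t\leq C\rho$. For $a\in\R$, consider the map that sends $(x,w)$ to
$$\Big(e^{-\lambda t}a+\int_0^te^{-\lambda(t-t')}\lan Q(h(t')),e\ran\,dt',\quad\mathcal G\,\Pi Q(h)\Big).$$
By \eqref{green} and \eqref{quad2}, the second component has $[\,\cdot\,]_t\leq C\rho^2$. Since $|\lambda|\leq\lambda_0/4$, the same estimates show that the map is Lipschitz with constant $C\rho$. For small $\rho$ it is therefore a contraction of $\mathcal B$. It has a unique fixed point $(x_a,w_a)$, which is a Lipschitz function of $a$.

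A time translate of a fixed point is again a fixed point, for a different value of $a$. By uniqueness, $\Phi_t(a):=x_a(t)$ defines a continuous flow on $\R$, and
$$\hat x_a(t)e+w_a(t)=H(\Phi_t(a)),\qquad H(a):=\hat ae+w_a(0).$$
The map $H:\R\to H^{k+1}$ is Lipschitz. If the orbit of $a$ stays in $[-\rho,\rho]$, then $H(\Phi_t(a))$ solves \eqref{DT}.

\emph{The orbit.} Write $h_*=a_*e+w_*$. If $C_0$ is large, then $|a_*|\leq\rho$ and the constant path $(a_*,w_*)$ lies in $\mathcal B$. It is a fixed point, and so is the zero path. Thus $0$ and $a_*$ are stationary for $\Phi$, and $a_*\neq0$ by uniqueness. The closed interval between them is invariant under $\Phi$ and lies in $[-\rho,\rho]$.

Not every point of this interval is stationary. Indeed, if $a\neq0$ is stationary, then $H(a)$ is a non-zero stationary solution of \eqref{DT} with $\|H(a)\|_{k+1}\leq C|a|$. By (b) and \eqref{quad},
$$\|H(a)\|_{k+2}\leq C'\|H(a)\|_{k+1}\|H(a)\|_{k+2}$$
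for some $C'$ depending on $\bg$. This is impossible when $a$ is small.

Take a non-stationary point $a$ of the interval. Its orbit is strictly monotone, and converges to stationary points as $t\to\pm\infty$. Since $H$ is Lipschitz, $h(t)=H(\Phi_t(a))$ has all the required properties.
\end{proof}

\subsection{Removing the Gauge}
\begin{proposition}\label{ungauge}
Let $h(t)$ be given by Proposition \ref{line}, with limits $h_\pm$, and put $\hat g(t)=\bg+h(t)$. If $\rho$ is smaller than a constant depending only on $\lambda_0$ and on uniform constants, then there are diffeomorphisms $\phi_t$ such that:

(1) $g(t)=\phi_t^*\hat g(t)$ solves \eqref{NRF},

(2) $\phi_t$ converges smoothly to diffeomorphisms $\phi_\pm$, and $g(t)$ converges smoothly to the Einstein metrics $\phi_\pm^*(\bg+h_\pm)$, as $t\to\pm\infty$,

(3) $g(t)$ is not independent of $t$.
\end{proposition}
\begin{proof}
The path $h(t)$ is small in $C^3$, and \eqref{DT} is a quasilinear parabolic system with scalar principal part. So $h$ is smooth, and each of its derivatives is bounded on $M\times\R$. We also have $\Ric(\hat g)\leq-\hat g$. In particular, the metrics $\bg+h_\pm$ are Einstein by Lemma \ref{gaugeEinstein}. Let $\phi_t$ be the flow of the time-dependent vector field $-W$, with $\phi_0=\mathrm{id}$. This gives (1).

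The tensor $\partial_th$ solves a linear parabolic system whose coefficients have bounded derivatives. Hence
$$\|\partial_th(t)\|_{C^j}\leq C_j\|\partial_th(t-1)\|_0\qquad\text{for every }j .$$
The right side is integrable over $\R$, because the curve has finite length. By \eqref{bianchi}, we have $\nabla^*\nabla W-\Ric(W)=B_{\hat g}(\partial_th)$. The operator on the left is invertible, with bounds independent of $t$. So every $C^j$ norm of $W$ is integrable over $\R$ as well. This proves (2).

Suppose that $g(t)=g$ is independent of $t$. The maps $\phi_t:(M,g)\to(M,\bg)$ solve the harmonic map flow, with tension field $\tau=-W\circ\phi_t$. Let $e_i$ be a $g$-orthonormal frame. The Bochner formula of Eells and Sampson \cite{ES} gives
$$(\partial_t-\Delta_g)|\tau|^2\leq2\sum_i\big\lan R_{\bg}(\tau,d\phi_te_i)d\phi_te_i,\tau\big\ran .$$
The vectors $d\phi_te_i$ are orthonormal for $\hat g$. So the sum equals $\Ric_{\bg}(\tau,\tau)+O(\rho)|\tau|^2$, which is at most $-|\tau|^2$. Since $\tau$ is bounded on $M\times\R$, the maximum principle gives $\tau=0$. Then $\phi_t=\mathrm{id}$ and $h(t)$ is constant, a contradiction.
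\end{proof}

\subsection{Conclusions}
\begin{proof}[Proof of Theorem \ref{main}]
We make the choices in the following order.

First, take $\lambda_0$ from Proposition \ref{spectrum}(2) and the bounds on the geometry from Proposition \ref{glue}. These depend only on $n$, and they determine the constants of Lemma \ref{slice} and of Propositions \ref{line} and \ref{ungauge}. Fix $\rho$ small enough for these two propositions, and small in terms of $\epsilon$.

Next, choose $\ell\in\Lambda$ slightly less than $\ell_c$, and let $s_1<s_c<s_2$ be the solutions of $\ell(s)=\ell$. We require that $s_1,s_2\in I$, that $|s_1-s_c|\leq\lambda_0$, and that $|s_1-s_2|$ is sufficiently small in terms of $\rho$.

Finally, take $R$ large and put $M=M_{\ell,R}$. Proposition \ref{glue} gives two Einstein metrics $\bg:=\bg_{s_1,R}$ and $\bg':=\bg_{s_2,R}$ on $M$. By Proposition \ref{approx}(2),
$$\|\bg'-\bg\|_{k+2}\leq C|s_1-s_2|+o(1)\qquad\text{as }R\to\infty .$$
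By Section \ref{model}, the maximum of $|\Rm|^2$ for $\bg_{s_i,R}$ tends to $2n(n-1)+c_n(1+s_i^{-2})^2$. So $\bg$ and $\bg'$ are not isometric when $R$ is large. Lemma \ref{slice} now gives a stationary solution $h_*=\phi_*\bg'-\bg\neq0$ of \eqref{DT}, with $\|h_*\|_{k+2}\leq\rho/C_0$.

For large $R$, conditions (a) and (b) of Proposition \ref{line} hold by parts (2) and (1) of Proposition \ref{spectrum}. Propositions \ref{line} and \ref{ungauge} give a non-constant solution $g(t)$ of \eqref{NRF} that satisfies (1). Lemma \ref{volume} gives the inequality in (2). Since $g_\pm$ have the same Einstein constant, a homothety between them would be an isometry, so there is none.

Each $g(t)$ is isometric to $\bg+h(t)$, and $\|h(t)\|_{C^d}\leq C\rho$. This gives (3). It also gives (4), with $\psi=\phi_+^{-1}\circ\phi_-$.
\end{proof}

\begin{remark}
The argument needs $\ell$ to be close to $\ell_c$. The numerical results of \cite{HW} suggest that the small black hole flows to the large one far from the critical length as well. We do not prove this, and we do not determine the Morse indices of $g_\pm$.
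\end{remark}

\section{Some Applications}
\begin{proof}[Proof of Corollary \ref{point}]
Let $g(t)$ be given by Theorem \ref{main}, and set
$$\tilde g(\tau)=2(n-1)\tau\;g\Big(\frac{\log\tau}{2(n-1)}\Big).$$
Then $\partial_\tau\tilde g=2(n-1)g-2E(g)=-2\Ric(\tilde g)$. The metrics $g(t)$ converge at both ends, so their curvatures and diameters are bounded. This gives (1). The limits in (2) are $2(n-1)g_-$ and $2(n-1)g_+$.
\end{proof}

Thus $\tilde g(\tau)$ and the self-similar solution $2(n-1)\tau g_-$ both come out of a point with the same blow-up limit, and they have different blow-down limits.

We end by checking that Theorem \ref{main} has no analogue in the classical settings.

\begin{proposition}\label{sharp}
Let $g(t)$, $t\in\R$, solve \eqref{NRF} over a closed connected manifold and converge smoothly to Einstein metrics $g_\pm$. If $n\in\{2,3\}$, or if $g_+$ and $g_-$ are K\"ahler for the same complex structure, then $g(t)$ is independent of $t$.
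\end{proposition}
\begin{proof}
If $n\leq3$, the metrics $g_\pm$ are hyperbolic. They have the same volume by the Gauss--Bonnet theorem or by Mostow rigidity. In the K\"ahler case, both K\"ahler classes equal $-2\pi c_1/(n-1)$, so the volumes agree again. The result follows from Lemma \ref{volume}.
\end{proof}

\section*{Appendix}
In this appendix we prove Proposition \ref{tubes}. The construction is that of \cite{Ago} and \cite{BT}, and Douba and Huang \cite{DH} used it to obtain a dense set of systoles. We repeat it in order to keep track of the width of the tube.

Let $\mathcal O=\mathbb Z[\sqrt2]$, and let $(\cdot,\cdot)$ be the bilinear form of $-\sqrt2x_0^2+x_1^2+\dots+x_n^2$. Its Galois conjugate is positive definite. For an integer $q\geq3$, let $\Gamma_q$ be the group of isometries of $\Hy^n$ given by matrices over $\mathcal O$ that are congruent to the identity modulo $q$. It is a torsion-free, orientation preserving, cocompact lattice. The injectivity radius of $\Hy^n/\Gamma_q$ tends to infinity with $q$.

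The hyperplanes $v^\perp$ with $v\in\mathcal O^{n+1}$ spacelike are dense among all hyperplanes. Let $\Lambda$ be the set of $\ell>0$ such that two of them, $H_1=v_1^\perp$ and $H_2=v_2^\perp$, are at distance $\ell/2$. Then $\Lambda$ is dense. Fix $\ell\in\Lambda$ and such a pair.

For $A\in\Gamma_q$ and $i,j\in\{1,2\}$, the number
$$c=(v_i,Av_j)-(v_i,v_j)$$
lies in $q\mathcal O$. By the Cauchy--Schwarz inequality, its Galois conjugate is bounded by a constant $C$ independent of $q$ and $A$. Taking norms, we see that either $c=0$ or $|c|\geq q^2/C$. There are three cases.

(1) If $c=0$ and $i=j$, then $Av_i-v_i$ is a null vector of the conjugate form. So $Av_i=v_i$.

(2) If $c=0$ and $i\neq j$, then $H_i$ and $AH_j$ are at distance $\ell/2$.

(3) If $c\neq0$, then $H_i$ and $AH_j$ are at distance at least $D_q$, where $D_q\to\infty$ as $q\to\infty$.

Therefore, for large $q$, distinct members of the family $\Gamma_qH_1\cup\Gamma_qH_2$ are at distance at least $\ell/2$. The family projects to a closed embedded totally geodesic hypersurface of $\Hy^n/\Gamma_q$.

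Let $N\subset\Hy^n$ be the compact solid cylinder between $H_1$ and $H_2$, of radius $\operatorname{arcsinh}R$ about their common perpendicular. For large $q$, $N$ embeds in $\Hy^n/\Gamma_q$. By (1) and (3), it meets no member of the family other than $H_1$ and $H_2$. Cut $\Hy^n/\Gamma_q$ along the hypersurface, take the component containing $N$, and let $X$ be its double. Then $X$ is a closed connected oriented hyperbolic manifold, and the double of $N$ is $T(\ell,R)$.

Finally, for large $q$, every open ball of radius $\ell/4$ in $\Hy^n$ embeds in the quotient and meets at most one member of the family. Considering separately the points within distance $\ell/12$ of the doubling locus and the remaining points, we see that the injectivity radius of $X$ is at least $\ell/12$. \qed

\end{document}
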